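\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\op}{\operatorname}

\title{Uniqueness of Scherk towers in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Sigma$ be a connected oriented minimal surface in $\R^n$ with the
area growth of two planes. We show that if some tangent cone of $\Sigma$
at infinity is not a pair of oriented planes, then $\Sigma$ is a singly
periodic Scherk surface or one of its explicit deformations in $\R^4$.
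No symmetry, genus bound or curvature bound is assumed. This solves the
uniqueness problem for oriented desingularizations of four half-planes
in every codimension. The main tool is an intersection formula on
$\Sigma\times\Sigma$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $\Sigma\subset\R^n$ be a connected, properly embedded minimal surface
without boundary. We say that $\Sigma$ has \emph{density two} if
\[
\lim_{R\to\infty}\frac{\op{Area}(\Sigma\cap B_R)}{\pi R^2}=2 .
\]
Such surfaces describe how the simplest singularities form in limits of
smooth minimal surfaces.

Meeks conjectured that in $\R^3$ the only examples are the catenoid and
Scherk's singly periodic surfaces. Meeks and Wolf \cite{mw} proved this
for surfaces with infinite symmetry group, and Bi \cite{bi} recently
proved it in general. Both proofs use Alexandrov reflection, which is
available only in codimension one. In $\R^n$, Edelen, Franco Reyna and
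Minter \cite{efm} classified the \emph{area-minimizing} surfaces of density
two. Scherk's surfaces are not of this kind.

We treat the Scherk half of the problem in $\R^n$. Here the asymptotic
cone consists of four half-planes with a common edge. When $n>3$ these
need not pair up into two planes, and the cone need not determine the
surface up to translation and dilation. As far as we know, no uniqueness
theorem was available in this setting, even for periodic surfaces of
unrestricted genus.

\subsection{Junctions and towers}

\begin{definition}
A \emph{junction} is a cone $C=H_1\cup\cdots\cup H_4$, where
\[
H_i=\{te+sv_i\mid t\in\R,\ s\ge0\},
\]
$e$ is a unit vector, and the $v_i$ are distinct unit vectors in $e^\perp$
with $\sum_i v_i=0$. An \emph{orientation} of $C$ is a choice of signs
$\epsilon_i$ with $\sum_i\epsilon_i=0$. It orients $H_i$ by
$(e,\epsilon_iv_i)$. An oriented junction is \emph{reducible} if it is a
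union of two oriented planes, and \emph{irreducible} otherwise.
\end{definition}

Extend the dot product complex bilinearly to $\C^n$, and put
$a_i=v_i+\ii\epsilon_ie$. Then $\sum_ia_i=0$, and
\begin{equation}\label{eqn:partner}
a_i\cdot a_j=0\iff\epsilon_iv_i=\epsilon_jv_j .
\end{equation}
For a given $i$, this holds for $j=i$ and for at most one other $j$. The
junction is irreducible exactly when $a_i\cdot a_j\ne0$ for all $i\neq j$.

Suppose $C$ is irreducible, and consider the multivalued harmonic map
\begin{equation}\label{eqn:tower}
x(z)=-\op{Re}\bigl(a_1\log z+a_2\log(z-1)+a_3\log(z-\lambda)\bigr).
\end{equation}
Since $a_1\cdot a_2+a_1\cdot a_3+a_2\cdot a_3=\frac12a_4\cdot a_4=0$,
clearing denominators shows that this map is conformal if and only if
\begin{equation}\label{eqn:lambda}
\lambda\,a_1\cdot a_2+a_1\cdot a_3=0 .
\end{equation}
This equation has a unique solution $\lambda$, and $\lambda\ne0,1$. The
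periods of $x$ are the multiples of $2\pi e$. So $x$ is a proper map on an
infinite cyclic cover of $\C\setminus\{0,1,\lambda\}$. It has density two,
and its image is at finite Hausdorff distance from $C$. By the
monotonicity formula it is an embedding.

\begin{definition}
A \emph{Scherk tower} is a surface obtained from \eqref{eqn:tower},
\eqref{eqn:lambda} by translation and dilation.
\end{definition}

If the $v_i$ are coplanar, then $C$ is a union of two planes. Up to sign
it has one irreducible orientation, and the tower is Scherk's classical
surface. Otherwise $C$ spans a copy of $\R^4$, and its three orientations
up to sign are all irreducible. These towers are obtained from the
classical ones by the deformation
$(x_1,x_2,x_3\cosh\sigma,x_3^*\sinh\sigma)$, where $x_3^*$ is the harmonic
conjugate of $x_3$. This deformation, including its effect on pieces of
Scherk's surfaces, appears in work of H.~Lee \cite{lee}.

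\subsection{The uniqueness theorem}

Suppose that $\Sigma$ is oriented and that a junction $C$ is a tangent cone
of $\Sigma$ at infinity, that is, a varifold limit of $\Sigma/R_j$ with
$R_j\to\infty$. The convergence is smooth away from the edge, so along a
subsequence $\Sigma$ orients each $H_i$. The signs sum to zero because the
limiting current has no boundary.

\begin{theorem}[uniqueness]\label{thm:main}
Let $\Sigma\subset\R^n$ be a connected, oriented, properly embedded minimal
surface of density two. Assume that either:
\begin{description}
\item{(a)} $\Sigma$ is at finite Hausdorff distance from a junction, or
\item{(b)} some tangent cone of $\Sigma$ at infinity is an irreducible
junction.
\end{description}
Then $\Sigma$ is a Scherk tower. In particular $\Sigma$ is periodic, its
quotient is a four-punctured sphere, and it lies in an affine subspace of
dimension at most four.
\end{theorem}

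We will see in \S\ref{sec:mono} that every tangent cone of $\Sigma$ is a
junction, a double plane, or a pair of planes meeting only at the origin.
This gives:

\begin{corollary}
If some tangent cone $C$ of $\Sigma$ at infinity is not a union of planes,
then up to translation and dilation $\Sigma$ is one of exactly three
surfaces determined by $C$.
\end{corollary}

In $\R^3$ the surface separates, so the signs $\epsilon_i$ alternate around
the edge and irreducibility is automatic. Thus part (b) contains the
theorem of \cite{bi} for a tangent cone made of two distinct planes.
Part (a) extends to all codimensions the theorem of \cite{mw} on periodic
surfaces with four Scherk ends. We do not treat the case, containing the
catenoid, in which every tangent cone is a pair of oriented planes; see
\S\ref{sec:conclusion}.

\subsection{The method}

Let $x:\Sigma\to\R^n$ be the inclusion. The equation
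$\partial x(p)\cdot\partial x(q)=0$ defines a divisor in the complex surface
$\Sigma\times\Sigma$, consisting of a multiple of the diagonal and a
remainder $Z$. On $Z$ the difference $p-q$ is again a conformal harmonic
map. Hence $dd^c\log|p-q|$ is nonnegative on $Z$.

In \S\ref{sec:formula} we compute the integral of this form over $Z$. The
contribution of the diagonal cancels the curvature terms precisely when
the density is two. In \S\ref{sec:estimates} we show that nothing is
contributed by infinity. The integral therefore vanishes, and in
\S\ref{sec:periodic} we deduce that $Z$ is a union of graphs of
translations. This proves (a). In \S\ref{sec:decay} we reduce (b) to (a).

Several ingredients have precedents in $\R^3$. Adding minimal surfaces at
points with the same normal goes back to Rosenberg and Toubiana \cite{rt}.
The constant $\tau$ of \S\ref{sec:tension}, its use to obtain compactness,
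and the reduction to finite distance all have counterparts in \cite{bi}.
The last step of the Scherk case in \cite{bi} also proves that an energy
of pairs of points with the same normal vanishes, though that energy is
defined using the reflection symmetries. The blow-up argument in
\S\ref{sec:decay} follows the general pattern of Simon \cite{simon}.

\section{Surfaces close to a junction}

\subsection{Monotonicity and compactness}\label{sec:mono}

For a vector $v$, we write $v^\perp$ for its component normal to the surface
under discussion. From now on $e^\perp$ has this meaning, and we call
vectors orthogonal to $e$ \emph{horizontal}.

A nonconstant, possibly branched, conformal harmonic map $x$ on a connected
Riemann surface satisfies
\begin{equation}\label{eqn:log}
\Delta\log|x|=2|x^\perp|^2/|x|^4
\end{equation}
away from its zeros, in the induced metric. If $x^\perp\equiv0$ then the
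image lies in a plane through $0$. If $x$ is proper of density two and does
not map into a plane, then by monotonicity it is an embedding.

Our surface $\Sigma$ satisfies
\begin{equation}\label{eqn:area}
\op{Area}(\Sigma\cap B_R(p))\le2\pi R^2\qquad(p\in\R^n,\ R>0).
\end{equation}
For $p\in\Sigma$ we have, as measures on $\Sigma$,
\begin{equation}\label{eqn:mu}
\Delta\log|x-p|=2\pi\delta_p+\mu_p,\qquad
\mu_p=\frac{2|(x-p)^\perp|^2}{|x-p|^4}\,dA,\qquad \mu_p(\Sigma)=2\pi .
\end{equation}
The last equation holds because the flux of $\log|x-p|$ through
$\partial B_R(p)$ is $2R^{-2}\op{Area}(\Sigma\cap B_R(p))$, which tends to
$4\pi$.

\begin{lemma}[compactness]\label{lem:compact}
A sequence of oriented, properly embedded minimal surfaces satisfying
\eqref{eqn:area} has a subsequence converging to a stationary integral
varifold $V$, with local Hausdorff convergence of supports. Every point of
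the support has density $1$ or $2$. The convergence is smooth near points
of density $1$, and $V$ is a cone about any point of density $2$.
\end{lemma}

\begin{proof}
Given Allard's compactness and regularity theorems \cite{allard} and
monotonicity, we need only exclude densities strictly between $1$ and $2$.
A tangent cone at such a point is again a limit of oriented surfaces. Its
link is a geodesic net \cite{aa} of length less than $4\pi$, with at most
three edges, counted with multiplicity, at each vertex. At a triple vertex
the edges are distinct and inherit orientations. The limiting current then
has nonzero boundary, which is impossible. So the link is one great circle.
\end{proof}

In particular, a tangent cone of $\Sigma$ at infinity is either smooth away
from $0$, and hence a pair of planes, or the product of a line with four
balanced rays. If two of these rays coincide, the cone is a double plane.
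Otherwise it is a junction.

\subsection{Wings}

Given a junction $C$, write $x=te+y$ with $y$ horizontal, and let $r=|y|$.
We say that $\Sigma$ is \emph{$h$-close} to $C$ in $B_R=B_R(0)$ if every
point of $\Sigma\cap B_R$ is within $h$ of $C$, and every point of
$C\cap B_R$ is within $h$ of $\Sigma$. We allow $R=\infty$. The symbol
$\lesssim$ denotes inequality up to a constant factor. In
Lemmas~\ref{lem:wings} and \ref{lem:conserve} the constants depend only on
$C$, and are uniform for nearby junctions.

\begin{lemma}[wings]\label{lem:wings}
There is a constant $\Lambda$ with the following property. Let $\Sigma$ be a
surface as in Lemma~\ref{lem:compact} which is $h$-close to $C$ in $B_R$.
Then in $B_{R/4}\cap\{r>\Lambda h\}$ it consists of four graphs
\[
te+sv_i+u_i(t,s),\qquad u_i\perp e,v_i,\qquad
|\nabla^lu_i|\lesssim hs^{-l}\quad(l\le3).
\]
\end{lemma}

\begin{proof}
Rescale by $1/r$ about the nearest point of the edge. As $r/h\to\infty$, any
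limit has support $C$ in $B_3$. It has multiplicity one by
\eqref{eqn:area}. Allard's theorem gives the graphs, and interior
estimates for the minimal surface system give the bounds.
\end{proof}

We call these graphs the \emph{wings}. They orient $C$. It follows from the
lemma that in $B_{R/4}$,
\begin{equation}\label{eqn:normal}
|e^\perp|\lesssim\frac h{h+r},\qquad |y^\perp|\lesssim h .
\end{equation}
We also have
\begin{gather}\label{eqn:metric}
|\nabla t|^2=1-|e^\perp|^2,\quad |\nabla r|^2=1-\frac{|y^\perp|^2}{r^2},\quad
\nabla t\cdot\nabla r=-\frac{e^\perp\cdot y^\perp}{r},\\
\label{eqn:lapr}
r\Delta r=|e^\perp|^2+|y^\perp|^2/r^2 .
\end{gather}
So $(t,r)$ are coordinates on each wing, in which the metric is Euclidean
up to $O(h^2/r^2)$. By this and \eqref{eqn:area}, the part of $\Sigma$ over
any square of side $h$ in the $(t,r)$ half-plane has area $O(h^2)$. We use
this without comment to estimate integrals.

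\section{Tension}\label{sec:tension}

We now find a quantity which is conserved along the edge. Fix a smooth
function $\eta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. For $\alpha\in C_c^\infty(\R)$ and $\rho>0$, define
\[
T_\rho(\alpha)=\int_\Sigma\eta(r/\rho)
\bigl(2\alpha(t)|e^\perp|^2-\alpha'(t)\,e^\perp\cdot y^\perp\bigr)dA .
\]
This expression is continuous under varifold convergence.

\begin{lemma}[conservation]\label{lem:conserve}
In the situation of Lemma~\ref{lem:wings}, let $\rho'\ge\rho\ge2\Lambda h$.
If the integrands are supported in $B_{R/4}$, then
\begin{align*}
|T_\rho(\alpha)-T_{\rho'}(\alpha)|&\lesssim h^2\|\alpha\|_{L^1}/\rho,\\
|T_\rho(\beta')|&\lesssim h^2\|\beta'\|_{L^1}/\rho+h^2\|\beta\|_{L^1}/\rho^2
\qquad(\beta\in C_c^\infty(\R)).
\end{align*}
\end{lemma}

\begin{proof}
Write $\eta$ for $\eta(r/\rho)$. The tangential divergence of $y$ is
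$|\nabla t|^2+2|e^\perp|^2$. So the first variation formula for the vector
field $\alpha\eta y$ gives
\begin{equation}\label{eqn:virial}
T_\rho(\alpha)=-\int\alpha\bigl(\eta|\nabla t|^2+r\eta_r|\nabla r|^2\bigr)dA .
\end{equation}
The difference of the integrands for $\rho$ and $\rho'$ is supported in
$\{r\ge\rho\}$. There it equals $\alpha$ times the $r$-derivative of a
compactly supported function of $r$, times $dt\,dr$, up to
$O(|\alpha|h^2/r^2)$. This proves the first estimate.

For the second, the vector field $\beta\eta e$ gives
\[
\int\beta'\eta|\nabla t|^2=-\int\beta\eta_r\nabla t\cdot\nabla r
=O(h^2\|\beta\|_{L^1}/\rho^2).
\]
The remaining term in \eqref{eqn:virial} is $O(h^2\|\beta'\|_{L^1}/\rho)$,
because $\int\beta'dt=0$.
\end{proof}

\begin{lemma}[tension]\label{lem:tension}
Let $\Sigma$ be a surface as in Lemma~\ref{lem:compact}, possibly
disconnected, which is $1$-close to $C$ in $\R^n$. There is a number
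$\tau\ge0$ such that:
\begin{description}
\item{(a)} $|T_\rho(\alpha)-2\tau\int\alpha|\lesssim\|\alpha\|_{L^1}/\rho$
for $\rho\ge2\Lambda$.
\item{(b)} As $L\to\infty$, the pushforward of $L^{-1}|e^\perp|^2dA$ by
$x\mapsto x/L$ converges to the measure $\tau\,dt$ on the edge.
\item{(c)} If $\tau=0$, then $\Sigma$ is a pair of disjoint planes.
\end{description}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:conserve}, $\lim_{\rho\to\infty}T_\rho$ exists and
annihilates derivatives. So it is a multiple of the integral.

(b) Take $\alpha(t)=\alpha_0(t/L)$ and $\rho=L$ in (a). By
\eqref{eqn:normal}, the term containing $\alpha'$ is $O(\log L)$, and the
rescaled measures tend to zero away from the edge. This proves (b), and
shows that $\tau\ge0$.

(c) Let $I(L)=\int_{|t|\le L}|e^\perp|^2$, so that $I(L)\lesssim L$ for
large $L$. Take $\alpha=\eta(|t|/L)$ and $\rho=kL$ with $k\ge1$. By (a),
\eqref{eqn:normal} and the Cauchy--Schwarz inequality,
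\[
I(L)\lesssim k^{-1}+\sqrt{k\,(I(2L)-I(L))}.
\]
If $I$ were unbounded, then the case $k=1$ would give $I(2L)\ge4I(L)$ for
large $L$, contradicting $I(L)\lesssim L$. So $I$ is bounded. Letting
$L\to\infty$ and then $k\to\infty$ gives $e^\perp\equiv0$. The second
fundamental form then annihilates $e$. Being trace free, it vanishes.
\end{proof}

\begin{assumption}\label{ass}
From here to the end of \S\ref{sec:periodic}, $\Sigma$ is as in
Theorem~\ref{thm:main}(a), scaled to be $1$-close to $C$ in $\R^n$.
Constants may depend on $\Sigma$.
\end{assumption}

Let $K$ be the Gauss curvature, let $\kappa=|K|\,dA$, and write $r_p=r(p)$.

\begin{lemma}[bounded geometry]\label{lem:bounded}
\leavevmode
\begin{description}
\item{(a)} $|K|\lesssim(1+r)^{-4}$. There is $c>0$ such that for each
$q\in\Sigma$, the part of $\Sigma$ within distance $4c(1+r_q)$ of $q$ is a
single graph of small slope.
\item{(b)} For each $k$, any two points of
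$\Sigma\cap\{r\le k,\ |t-t_0|\le k\}$ are joined in $\Sigma$ by a path of
length bounded independently of $t_0$.
\item{(c)} $\kappa(\Sigma)=\infty$.
\end{description}
\end{lemma}

\begin{proof}
Since $\Sigma$ is connected, $\tau>0$. Let $V$ be a limit of translates
$\Sigma-t_je$. It is $1$-close to $C$, and by Lemma~\ref{lem:tension}(a) the
vector $e$ is not everywhere tangent to it.

If $V$ were singular, it would be a cone, and hence a translate of $C$. If
it were smooth and disconnected, it would consist of two planes parallel
to planes in $C$. In both cases $e$ would be tangent. So every such limit
is smooth, connected and of multiplicity one, and in particular nonflat.
Together with Lemma~\ref{lem:wings}, this gives all three assertions by
contradiction.
\end{proof}

We write $W(q)=\Sigma\cap B_{c(1+r_q)}(q)$, taking $c$ small. Note that
$\kappa(B_L)\lesssim L$ for $L\geq 1$.

\section{An intersection formula}\label{sec:formula}

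Normalize $dd^c$ so that $dd^cu=\Delta u\,dA$ on a Riemann surface. On
$\Sigma\times\Sigma$, define a holomorphic section of the canonical bundle
and a function by
\[
S(p,q)=\partial x(p)\cdot\partial x(q),\qquad
f(p,q)=\log\frac{|S(p,q)|}{|\partial x(p)|\,|\partial x(q)|}\le0 .
\]
On the $i^{th}$ wing, the complex line spanned by $\partial x$ converges to
$\C a_i$ as $r\to\infty$, uniformly in $t$. So $S\not\equiv0$ by
\eqref{eqn:partner}. Conformality implies that $S$ vanishes on the diagonal
to some order $m\ge2$. Let $Z$ be the rest of the divisor of $S$.

Off the diagonal, define
\[
\Omega=dd^c\log|p-q| .
\]
Its restriction to $\{p\}\times\Sigma$ is $\mu_p$. Since $p-q$ is
pluriharmonic, $|\Omega|\lesssim|p-q|^{-2}$.

\begin{lemma}[positivity]\label{lem:positive}
The form $\Omega$ is nonnegative on $Z$. If it vanishes on an irreducible
component of $Z$, then $p-q$ is constant on that component.
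\end{lemma}

\begin{proof}
On the normalization of the component, $D=p-q$ is harmonic, and
$\partial D\cdot\partial D=-2S=0$. So $\Omega\ge0$ by \eqref{eqn:log}.

Suppose that $\Omega=0$ there and $D$ is not constant. Then $D$ maps into a
plane $\Pi$ through $0$, and $\partial D$ is a multiple of a fixed null vector
$b\in\Pi\otimes\C$. Neither $p$ nor $q$ is constant on the component, since
$\Sigma$ is not flat. We have $\partial x(p)\cdot\partial D=0$. Hence
$b\cdot\partial x=0$ on an open subset of $\Sigma$, and so everywhere.

Thus the component of $\partial x$ in $\Pi\otimes\C$ is a multiple of $b$. If
$x'$ is the projection of $x$ to the orthogonal complement of $\Pi$, then
$x'$ is conformal and harmonic, and
\[
S(p,q)=\partial x'(p)\cdot\partial x'(q).
\]
Passing to the limit on the wings, the same projection is conformal on each
$H_i$. The factor $\sigma$ is the same for all $i$, since each $H_i$ contains
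$e$. Also $\sigma>0$, since $C\not\subset\Pi$. So $|x'|=\sigma|x|+O(1)$, and
the Jacobian of $x'$ tends to $\sigma^2$ as $r\to\infty$. Therefore $x'$ is
proper and has density two.

The map $x'$ is not injective, because $x'(p)=x'(q)$ on our component. So it
maps into a plane. Then $\partial x'$ is a multiple of a fixed null vector
and $S\equiv0$, a contradiction.
\end{proof}

Let $\kappa_1,\kappa_2$ be the pullbacks of $\kappa$ from the two factors.

\begin{proposition}[intersection formula]\label{prop:formula}
The form $\Omega$ is locally bounded on $\Sigma\times\Sigma$. For
$\xi\in C_c^\infty(\Sigma\times\Sigma)$,
\begin{equation}\label{eqn:formula}
2\pi\int_Z\xi\,\Omega+2\pi m\int_\Sigma\xi(p,p)\,\kappa
=\int_{\Sigma\times\Sigma}\bigl(f\,dd^c\xi+\xi(\kappa_1+\kappa_2)\bigr)\wedge\Omega .
\end{equation}
\end{proposition}

\begin{proof}
In a holomorphic coordinate write $x=2\op{Re}X$, with $X$ holomorphic and
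$X'\cdot X'=0$. Near the diagonal put $w=z_1-z_2$ and
$X(z_1)-X(z_2)=w\Psi$. Then $\Psi=X'((z_1+z_2)/2)+O(w^2)$, so
$\Psi\cdot\Psi=w^2g$ with $g$ holomorphic. Hence
\[
|p-q|^2=2|w|^2\bigl(|\Psi|^2+\op{Re}(g\,w^3/\overline w)\bigr).
\]
It follows that $\varphi=\log|p-q|-\log|w|$ is of class $C^{1,1}$, and
$\Omega=dd^c\varphi$. On the diagonal, $\varphi$ is $\log|X'|$ plus a
constant, and $dd^c\log|X'|=\kappa$.

So $\Omega$ has a local $C^{1,1}$ potential $\varphi$ everywhere. By a
partition of unity we may assume that $\xi$ is supported where one such
potential is defined. The Poincar\'e--Lelong formula says that
\[
dd^cf=2\pi[\op{div}S]-\kappa_1-\kappa_2 .
\]
Pair this with $\xi\,dd^c\varphi_\epsilon$, where $\varphi_\epsilon$ is a
mollification, and let $\epsilon\to0$. The integrals over
$\Sigma\times\Sigma$ converge by dominated convergence, since $f$ is locally
integrable. The integral over the normalization of each component of
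$\op{div}S$ converges after moving $dd^c$ onto $\xi$. We may then move it
back, since $\varphi$ is $C^{1,1}$ there.
\end{proof}

\section{Estimates at infinity}\label{sec:estimates}

The goal of this section is the following.

\begin{proposition}[vanishing]\label{prop:vanish}
We have $m=2$, and $\Omega$ vanishes on $Z$.
\end{proposition}

Formally, this is \eqref{eqn:formula} with $\xi=1$: by \eqref{eqn:mu} the
right side is then $4\pi\int\kappa$. But the total curvature is infinite,
so the cutoff must be chosen with some care. We write
$\eta_L(q)=\eta(|q|/L)$.

\subsection{The size of $f$}

\begin{lemma}[growth]\label{lem:harnack}
Let $w\ge0$ be locally integrable on $\Sigma$, with $\Delta w\le|K|$.
Suppose that $w\lesssim1$ on the part $\{r\ge r_1\}$ of one wing. Then the
mean of $w$ over $W(q)$ is $O((1+r_q)^{3/2})$. The constant depends only
on $\Sigma$, $r_1$ and the assumed bound.
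\end{lemma}

\begin{proof}
On each ball in Lemma~\ref{lem:bounded}(a), $w$ becomes superharmonic after
adding a bounded nonnegative function. By the weak Harnack inequality, the
mean of $w$ over $W(q)$ is at most a constant times $1+\inf w$, the
infimum being taken over the ball of twice the radius. Using chains of
such balls and Lemma~\ref{lem:bounded}(b), we get the claim when $r_q$ is
bounded.

Now let $q$ have coordinates $(t_0,\rho)$ on some wing, with $\rho$ large.
After increasing $r_1$, equations \eqref{eqn:metric} and \eqref{eqn:lapr}
show that $\tilde w=w+1-1/r$ is nonnegative and superharmonic on
$\{r\ge r_1\}$. They also show that
\[
\beta=\Bigl(\frac{r-r_1}{\rho}\Bigr)^{3/2}-\frac{(t-t_0)^2}{100\rho^2}
\]
is subharmonic on the rectangle $r_1<r<\rho$, $|t-t_0|<10\rho$. We have
$\beta\le1$ on the side $r=\rho$, and $\beta\le0$ on the other sides.

Let $k$ be the infimum of $\tilde w$ on the side $r=\rho$. Then
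$\tilde w\ge k\beta$ on the rectangle. Near $(t_0,r_1+2)$ we have
$\beta\gtrsim\rho^{-3/2}$, while the mean of $\tilde w$ is bounded. So
$k\lesssim\rho^{3/2}$. A chain of boundedly many balls along the side
$r=\rho$ completes the proof.
\end{proof}

Define
\[
\psi(p)=\int f(p,q)\,d\mu_p(q)\le0 .
\]

\begin{lemma}\label{lem:psi}
\leavevmode
\begin{description}
\item{(a)} If $E\subset\Sigma$ is compact, then
$\int_E\int_{\Sigma\cap B_L}|f|=O(L^2)$.
\item{(b)} $\int|\psi(p)|\,(1+|p|)^{-2}(1+r_p)^{-2}dA<\infty$.
\end{description}
\end{lemma}

\begin{proof}
Choose $r_1$ large. If $r_p\ge r_1$, then by \eqref{eqn:partner} the function
$-f(p,\cdot)$ is uniformly bounded on the part $\{r\ge r_1\}$ of some wing.
Its Laplacian is at most $|K|$. So Lemma~\ref{lem:harnack} gives
\begin{equation}\label{eqn:f1}
\op{mean}_{W(q)}|f(p,\cdot)|\lesssim(1+r_q)^{3/2}\qquad(r_p\ge r_1).
\end{equation}
We claim that for all $p$ and $q$,
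\begin{equation}\label{eqn:f2}
\op{mean}_{W(p)\times W(q)}|f|\lesssim(1+r_q)^{3/2}.
\end{equation}
By \eqref{eqn:f1} we may assume that $r_p$ is bounded. Let $w$ be the mean of
$-f$ over $W(p)$ in the first variable. By \eqref{eqn:f1} and the symmetry of
$f$, we have $w\lesssim1$ on $\{r\ge r_1\}$. So Lemma~\ref{lem:harnack} gives
\eqref{eqn:f2}.

Part (a) follows from \eqref{eqn:f1} with the variables exchanged where
$r_q\ge r_1$, and from \eqref{eqn:f2} elsewhere.

For (b), put $d=1+r_p+|p-q|$. The density of $\mu_p$ at $q$ is bounded by a
constant times
\begin{equation}\label{eqn:kernel}
M(p,q)=d^{-2}(1+r_q)^{-2}+d^{-4}(1+r_p)^2 .
\end{equation}
For $q\in W(p)$ this follows from Lemma~\ref{lem:bounded}(a). Otherwise
$|p-q|\gtrsim d$, and \eqref{eqn:normal} gives
$|(q-p)^\perp|\lesssim|p-q|/(1+r_q)+1+r_p$.

The function $M$ varies by a bounded factor on each $W(p)\times W(q)$. Using
a covering by such sets with bounded overlap, \eqref{eqn:f2} lets us replace
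$|f|$ by $(1+r_q)^{3/2}$ in the integral to be estimated. Now
\[
\int M(p,q)(1+r_q)^{3/2}dA(q)\lesssim(1+r_p)^{3/2},
\]
and $\int(1+|p|)^{-2}(1+r_p)^{-1/2}dA$ is finite.
\end{proof}

Let $\chi\in C_c^\infty(\Sigma)$, and put $\xi=\chi(p)\eta_L(q)$ in
\eqref{eqn:formula}. The terms containing a derivative of $\eta_L$ are
$O(L^{-3}\cdot L^2)$, by Lemma~\ref{lem:psi}(a) and the bound on $\Omega$.
Letting $L\to\infty$ and using $\mu_p(\Sigma)=2\pi$, we obtain
\begin{multline}\label{eqn:main}
2\pi\int_Z\chi(p)\,\Omega+2\pi(m-2)\int\chi\,\kappa\\
=\int\psi\,\Delta\chi\,dA+\int\bigl(\mu_q(\chi)-2\pi\chi(q)\bigr)\kappa(q).
\end{multline}
Here $\mu_q(\chi)$ means $\int\chi\,d\mu_q$.

\subsection{A logarithmic cutoff}

Let $\vartheta$ be a smooth convex function with
$\vartheta(\sigma)=\max(\sigma,0)$ for $|\sigma|\ge1/2$. For $R\ge1$ define
\[
G_R=\log R+\vartheta(\log(|x|/R)),\qquad \nu_R=\Delta G_R\,dA .
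\]
By \eqref{eqn:log}, $\nu_R$ is a nonnegative measure. Its mass is $4\pi$.
Since $|x^\perp|\lesssim(1+|x|)/(1+r)$ by \eqref{eqn:normal}, we have
\begin{equation}\label{eqn:nu}
\nu_1\lesssim(1+|x|)^{-2}(1+r)^{-2}dA .
\end{equation}

We will take $\chi=\chi_R=G_R-G_1$. This satisfies
$0\le\chi_R\le\log^+(2R/|x|)$, and $\chi_R/\log R\to1$ on compact sets. For
$q\in\R^n$ let
\[
U_R(q)=\int\log|q-p|\,d\nu_R(p)-4\pi G_R(q).
\]
By \eqref{eqn:mu}, for $q\in\Sigma$ we have
\begin{equation}\label{eqn:green}
\mu_q(\chi_R)-2\pi\chi_R(q)=U_R(q)-U_1(q).
\end{equation}

\begin{lemma}[outer scale]\label{lem:outer}
If $|q|\le10R$, then $|U_R(q)|\lesssim(1+r_q)/R$.
\end{lemma}

\begin{proof}
Since $\nu_R$ has mass $4\pi$,
\[
U_R(q)=\int\log\frac{|q-p|}{R}\,d\nu_R(p)-4\pi\vartheta(\log(|q|/R)).
\]
Write $\nu_R=R^{-2}g(|x|/R)\,dA+\nu'$, where $g(s)=s^{-2}\vartheta''(\log s)$.
The remainder $\nu'$ is supported in $\{|x|\ge R/2\}$, and $|\nu'|$ obeys the
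bound \eqref{eqn:nu}. So it contributes $O(1/R)$.

In the main term, replace $\Sigma$ by $C$. This discards a region of area
$O(1)$ per unit length of the edge. It moves the other points by $O(1)$, and
changes their area element by $O(r^{-2})$. Each of these changes the
integral by $O(1/R)$. Next, move $q$ to the nearest point of the edge. This
changes both terms by $O(r_q/R)$.

What remains is zero. Indeed, in a plane through the origin the logarithmic
potential of $\Delta G_R$ is $2\pi G_R$. By reflection, at a point of the
edge each $H_i$ contributes half of this.
\end{proof}

The next lemma uses the fact that the tension is constant along the edge.

\begin{lemma}[inner scale]\label{lem:inner}
As $|q|\to\infty$,
\[
U_1(q)=o(|q|^{-1})+O(r_q|q|^{-2}\log|q|).
\]
\end{lemma}

\begin{proof}
For large $|q|$ we have $U_1(q)=\int\log(|q-p|/|q|)\,d\nu_1(p)$.
Differentiate, split the integral at $|p|=|q|/2$, and use \eqref{eqn:nu}.
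This gives $|\nabla U_1|\lesssim|q|^{-2}\log|q|$ in $\R^n$. So it suffices to
show that $U_1(\pm Le)=o(1/L)$. The two signs are alike, and we treat
\begin{equation}\label{eqn:onaxis}
L\,U_1(Le)=L\int\log|e-x/L|\,d\nu_1 .
\end{equation}

\underline{Step 1}: We show that $\int t\,\eta_L\,d\nu_1\to0$.

Since $t$ is harmonic, $\int\nabla t\cdot\nabla F=0$ for each compactly
supported $F$. The vector field $\eta_L\nabla G_1$ is the gradient of such a
radial function. So for large $L$,
\[
\int t\,\eta_L\,d\nu_1=-\int t\,\nabla\eta_L\cdot\nabla\log|x|\,dA .
\]
The ambient gradient of $\eta_L$ is $gx$, where $g=O(L^{-2})$ is supported in
$\{L\le|x|\le2L\}$. Add the identity
$0=\int\nabla t\cdot\nabla\eta_L=\int g\,(t-e^\perp\cdot x^\perp)$ to get
\[
\int t\,\eta_L\,d\nu_1=-\int g\;x^\perp\cdot\bigl(e-tx/|x|^2\bigr)^\perp dA .
\]
Now $e-tx/|x|^2=(r^2e-ty)/|x|^2$ has normal component $O(1/|x|)$, by
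\eqref{eqn:normal}. So the integrand is $O(L^{-2}(1+r)^{-1})$, and the
integral is $O(L^{-1}\log L)$.

\underline{Step 2}: Fix a small $\delta>0$, and split \eqref{eqn:onaxis}
using the cutoff $\eta_{\delta L}$. In the inner part,
$\log|e-x/L|=-t/L+O(|x|^2/L^2)$. By Step 1 and \eqref{eqn:nu}, this part is
$o(1)+O(\delta)$.

In the outer part, \eqref{eqn:normal} gives
\[
\nu_1=\Bigl(\frac{2t^2|e^\perp|^2}{|x|^4}+O\bigl(|x|^{-3}(1+r)^{-1}\bigr)\Bigr)dA .
\]
By Lemma~\ref{lem:tension}(b), the pushforward of $L\nu_1$ by $x\mapsto x/L$
converges away from $0$ to $2\tau t^{-2}dt$ on the edge. By \eqref{eqn:nu},
the logarithm is uniformly integrable near $e$ and near infinity. So the
outer part converges to
\[
2\tau\int_0^\infty(1-\eta(t/\delta))\,\frac{\log|1-t^2|}{t^2}\,dt .
\]
This tends to zero with $\delta$, because
$\int_0^\infty t^{-2}\log|1-t^2|\,dt=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
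Put $\chi=\chi_R$ in \eqref{eqn:main}. Since $\psi\le0$ and $\nu_R\ge0$,
\[
\int\psi\,\Delta\chi_R\,dA\le\int|\psi|\,d\nu_1 .
\]
This is finite by \eqref{eqn:nu} and Lemma~\ref{lem:psi}(b), and it does not
depend on $R$.

Consider the last integral in \eqref{eqn:main}, and recall that
$|K|\lesssim(1+r)^{-4}$. Where $|q|\ge10R$ we have $\chi_R(q)=0$, and
\eqref{eqn:kernel} gives
\[
\mu_q(\chi_R)\lesssim R|q|^{-2}+R^2(1+r_q)^2|q|^{-4}.
\]
So this region contributes $O(1)$. Where $|q|\le10R$ we use
\eqref{eqn:green}. The term $U_R$ contributes $O(1)$ by
Lemma~\ref{lem:outer}. The term $U_1$ contributes $o(\log R)$ by
Lemma~\ref{lem:inner}.

Thus the left side of \eqref{eqn:main} is at most $o(\log R)$. Both of its
integrands are nonnegative. Dividing by $\log R$ and applying Fatou's
lemma, we find that $\int_Z\Omega=0$ and $(m-2)\kappa=0$.
\end{proof}

\section{Periodicity}\label{sec:periodic}

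We can now prove Theorem~\ref{thm:main}(a).

\underline{Step 1}: $Z$ is nonempty.

Suppose it is empty. By \eqref{eqn:partner}, none of the holomorphic forms
$a_i\cdot\partial x$ vanishes identically. Choose $p$ at which all four are
nonzero, and let $w=-f(p,\cdot)$. Then $w$ is bounded far out on every wing.
By Lemma~\ref{lem:harnack}, its means near the edge are bounded too. Since
$Z$ is empty and $m=2$, we have $dd^cw=\kappa-4\pi\delta_p$. So
\[
\int\eta_L\,\kappa=4\pi+\int w\,\Delta\eta_L\,dA=O(1).
\]
This contradicts Lemma~\ref{lem:bounded}(c).

\underline{Step 2}: $\Sigma$ is periodic.

By Proposition~\ref{prop:vanish} and Lemma~\ref{lem:positive}, on each
component of $Z$ the difference $p-q$ is a nonzero constant $D$. So $\Sigma$
and $\Sigma+D$ share an open set, and hence coincide. Translation by $D$
preserves the orientation, because $S\neq0$ at points with oppositely
oriented parallel tangent planes. The cone $C$ must be invariant in the
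direction of $D$, so $D\in\R e$.

Let $\Gamma$ be the group of orientation-preserving translations of
$\Sigma$. It is a nontrivial closed subgroup of $\R e$. It is discrete
since $e^\perp\not\equiv0$, so it is generated by some $\ell e$ with
$\ell>0$. The divisor of $S$ is $\Gamma$-invariant in each variable.
Therefore it is exactly twice the sum of the graphs of the elements of
$\Gamma$.

\underline{Step 3}: The quotient has genus zero.

The surface $\Sigma/\Gamma$ is the union of a compact set and four annuli
coming from the wings. On the $i^{th}$ wing, let $t^*$ be a harmonic
conjugate of $t$. By \eqref{eqn:metric}, $dt^*=\epsilon_i\,dr+O(r^{-2})$. So
$t^*$ has no period around the annulus, and
\[
z=\exp\bigl(2\pi\ii\epsilon_i(t+\ii t^*)/\ell\bigr)
\]
identifies the end with a punctured disc. In this coordinate $2\partial x$
has a simple pole, with residue $-(\ell/2\pi)a_i$.

Let $g$ be the genus of the compactified quotient. Take $p$ with
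$a_i\cdot\partial x(p)\ne0$ for all $i$. Then $S(p,\cdot)$ descends to a
meromorphic 1-form with four simple poles. By Step 2, its only zero is a
double zero at the image of $p$. Hence $2g-2=2-4$, and $g=0$.

\underline{Step 4}: Put the punctures at $0,1,\lambda,\infty$. The residues
determine $\partial x$, so $x$ is given by \eqref{eqn:tower} up to
translation and dilation. Conformality gives \eqref{eqn:lambda}. Thus
$a_1\cdot a_2$, $a_1\cdot a_3$, $a_1\cdot a_4$ are proportional to $1$,
$-\lambda$, $\lambda-1$. They are not all zero by \eqref{eqn:partner}, so
none is zero. The other three products equal these, since $\sum_ia_i=0$.
So $C$ is irreducible and $\Sigma$ is a Scherk tower. \qed

\section{From a tangent cone to finite distance}\label{sec:decay}

We now drop Assumption~\ref{ass} and prove Theorem~\ref{thm:main}(b). Let $C$
be the given irreducible junction. Choose the origin at a point of $\Sigma$
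where $K\ne0$; this does not affect the tangent cones. We measure the
distance between junctions using the vectors $e,v_1,\ldots,v_4$. In this
section, closeness of $\Sigma$ to a junction near $C$ includes the
requirement that the wings induce the signs $\epsilon_i$ of $C$.

\begin{lemma}[decay]\label{lem:decay}
There are $\theta\in(0,1)$ and positive constants $\delta,h_*,A$ with the
following property. Suppose that $\Sigma$ is $h$-close to $C'$ in $B_R$,
where $|C'-C|\le\delta$ and $h_*\le h\le\delta R$. Then $\Sigma$ is
$\theta^{3/2}h$-close in $B_{\theta R}$ to a junction $C''$ with
$|C''-C'|\le Ah/R$.
\end{lemma}

\begin{proof}
Consider a sequence of such data with $C'\to C$, $h\to\infty$ and
$h/R\to0$. We suppress the index and pass to subsequences freely. We will
find junctions $C''$ with $|C''-C'|\lesssim h/R$ such that, for each small
fixed $\theta$, the surface is eventually $O(\theta^2h)$-close to $C''$ in
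$B_{\theta R}$. All implied constants will depend only on $C$. The lemma then
follows by contradiction.

After small rotations we may assume that $C'$ has the same edge as $C$. Let
$u_i$ be the graph functions over $C'$. Let $P_i$ be the orthogonal
projection of the horizontal space onto the complement of $v_i$. The sum
$P=\sum_iP_i$ is invertible on the horizontal space, since the $v_i$ are not
all parallel.

\underline{Step 1}: For any sequence of heights $|t_0|\le R/20$, each limit
$V$ of $(\Sigma-t_0e)/h$ is a translate $C+w$ with $w$ horizontal. If $t_0=0$,
then $w=0$.

The limit $V$ is $1$-close to $C$. If it is singular, then it is a cone by
Lemma~\ref{lem:compact}, and hence a translate of $C$. When $t_0=0$ the
curvature at the origin blows up. So the origin is a point of density two,
and $V=C$.

For general $t_0$, apply Lemma~\ref{lem:conserve} to $\Sigma/h$. Fix $\alpha$
with $\int\alpha=1$, and let $\tilde\alpha$ be its translate by $t_0/h$. Then
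$\alpha-\tilde\alpha=\beta'$ with $\|\beta\|_{L^1}\lesssim R/h$. Comparing
through the radius $\rho'=R/(20h)$ gives
\[
|T_\rho(\alpha)-T_\rho(\tilde\alpha)|\lesssim1/\rho+h/R .
\]
For fixed $\rho$ we have $T_\rho(\alpha)\to0$, by the case $t_0=0$. So if $V$
is smooth, its tension is zero, and it is a pair of disjoint planes by
Lemma~\ref{lem:tension}(c). Smooth convergence then orients these planes
compatibly with the wings. This contradicts the irreducibility of $C$.

\underline{Step 2}: We identify $w$.

The functions $h^{-1}u_i(Rt,Rs)$ converge, smoothly in the interior of the
half-disc of radius $1/5$, to harmonic functions $\bar u_i$ with
$|\bar u_i|\lesssim1$. Let $N=\sum_iu_i$, extended evenly in $s$ and set equal
to zero for $|s|\le2\Lambda h$. Let $\bar N$ be the even extension of
$\sum_i\bar u_i$. Write $\Delta_0$ for the flat Laplacian.

Let $F$ be a smooth function on $\R^2$ which is even in the second variable.
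Suppose that it is supported in a disc of radius $\rho\gg h$ centered on the
edge and contained in the disc of radius $R/5$. By \eqref{eqn:metric} and
\eqref{eqn:lapr},
\[
\Delta\bigl(F(t,r)\bigr)=(\Delta_0F)(t,r)
+O\bigl(\|\nabla^2F\|_\infty h^2/(h+r)^2\bigr).
\]
We have $\int_\Sigma y\,\Delta(F(t,r))=0$, because $y$ is harmonic. On the
wings, $y=rv_i'+u_i(t,r)+O(h^2/r)$, where the directions $v_i'$ of $C'$ sum to
zero. Therefore
\begin{equation}\label{eqn:neumann}
\Bigl|\int N\,\Delta_0F\Bigr|\lesssim\|\nabla^2F\|_\infty\,h^2\rho\log(\rho/h).
\end{equation}
In particular $\bar N$ is harmonic across the edge.

Let $\phi_\rho$ be a radial mollifier at scale $\rho$. For
$\rho\le\rho'\le2\rho$ we can write $\phi_\rho-\phi_{\rho'}=\Delta_0F$, with $F$
radial, supported in the disc of radius $2\rho$, and
$\|\nabla^2F\|_\infty\lesssim\rho^{-2}$. Summing \eqref{eqn:neumann} over
dyadic scales gives, for large fixed $k$,
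\[
\bigl|(N*\phi_{kh})(t_0,0)-(N*\phi_{R/20})(t_0,0)\bigr|\lesssim hk^{-1}\log k .
\]
Divide by $h$ and pass to the limit, with $t_0/R\to t$. By Step 1 the first
term tends to $Pw+O(1/k)$. The second tends to $\bar N(t,0)$. Letting
$k\to\infty$, we get
\[
w=\gamma(t),\qquad\text{where }\gamma(t)=P^{-1}\bar N(t,0).
\]
The function $\gamma$ is smooth with bounded derivatives for $|t|\le1/20$, and
$\gamma(0)=0$.

\underline{Step 3}: We expand $\bar u_i$ at the origin.

By Steps 1 and 2, for large fixed $k$ we have
$h^{-1}u_i(Rt,kh)\to P_i\gamma(t)$ uniformly for $|t|\le1/20$. The minimal
surface system gives $|\Delta_0u_i|\lesssim h^3s^{-4}$. Use the barrier
$h^3s^{-2}$ on the rectangle $|t|\le R/20$, $kh\le s\le R/20$. It shows that
$u_i/h$ differs by $O(k^{-2})$ from the harmonic function with the same
boundary values.

It follows that $\bar u_i$ has boundary values $P_i\gamma$. It also follows
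that $u_i/h$ differs from the rescaled $\bar u_i$ by $O(k^{-2})+o(1)$,
uniformly on $\{s\ge kh\}\cap B_{R/40}$. Boundary estimates for harmonic
functions now give
\begin{equation}\label{eqn:taylor}
\bar u_i(t,s)=tP_i\gamma'(0)+sc_i+O(t^2+s^2),
\end{equation}
where the $c_i$ are bounded and orthogonal to $e$ and $v_i$. Since $\bar N$
is smooth and even, $\sum_ic_i=0$.

\underline{Step 4}: We define $C''$.

The map sending four horizontal unit vectors to their sum is a submersion at
$(v_1,\ldots,v_4)$, because $P$ is invertible. So there are horizontal unit
vectors $v_i'+(h/R)c_i+o(h/R)$ with sum zero. To the resulting junction apply
the smallest rotation taking $e$ to the direction of $e+(h/R)\gamma'(0)$. Call
the result $C''$.

In $B_{\theta R}$, up to errors $o(h)$, the edge of $C''$ is displaced from
that of $C'$ by $(h/R)t\gamma'(0)$. Its half-planes are displaced normally by
$(h/R)(tP_i\gamma'(0)+sc_i)$. Take $k\ge1/\theta$. Then $\Sigma$ is eventually
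$O(\theta^2h)$-close to $C''$ in $B_{\theta R}$. This follows from Step 3 where
$s\ge kh$, and from Steps 1 and 2 where $r\le2kh$. The wings are the same
sheets as before, so the signs are unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Since $C$ is a tangent cone, $\Sigma$ is $h_j$-close to $C$ in $B_{R_j}$, where
$h_j\ge h_*$ and $h_j/R_j\to0$. For large $j$, apply Lemma~\ref{lem:decay}
repeatedly. After $l$ steps,
\[
h=\theta^{3l/2}h_j,\qquad R=\theta^lR_j,\qquad h/R=\theta^{l/2}h_j/R_j .
\]
The total change in the junction is $O(h_j/R_j)$, so we can continue until $h$
first drops below $h_*$. At that point $h\ge\theta^{3/2}h_*$, and so
$R\ge\theta^{3/2}h_*R_j/h_j$.

Thus $\Sigma$ is $h_*$-close to junctions converging to $C$, in balls whose
radii tend to infinity. Hence it is $h_*$-close to $C$ in $\R^n$, and part (a)
applies.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

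1. Theorem~\ref{thm:main} does not classify all oriented surfaces of density
two in $\R^n$. It leaves out those whose tangent cones are all pairs of
oriented planes, possibly coincident. Examples are the catenoid and the
complex conics. Part (a) shows that no connected example stays at finite
distance from a reducible junction. Our proof of Lemma~\ref{lem:decay} does
not apply to such a junction, because its two planes can be pulled apart in
$\R^4$ without creating tension.

\medskip
\noindent
2. Orientability is used in an essential way, since it makes
$\Sigma\times\Sigma$ a complex surface. Passing to the oriented double cover
of a nonorientable surface doubles the density and destroys the cancellation
in \eqref{eqn:main}. We make no claim about that case.

\end{document}
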